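\documentclass{elsarticle}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{tikz-cd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Set}{\mathrm{Set}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Fam}{\mathrm{Fam}}
\newcommand{\oSet}{\mathrm{oSet}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Spc}{\mathsf{Spc}}
\newcommand{\Cat}{\mathsf{Cat}}
\newcommand{\Catw}{\mathsf{Cat}_\omega}
\newcommand{\Opi}{\mathsf{Op}_\infty}
\newcommand{\Opf}{\mathsf{Op}_\infty^{\mathrm{fl}}}
\newcommand{\Res}{\mathsf{Res}}
\newcommand{\cA}{\mathcal{A}}
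\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\mk}{\mathrm{mk}}
\newcommand{\Disk}{\mathbb{D}}
\newcommand{\Sphere}{\mathbb{S}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\begin{frontmatter}

\title{Many-to-one computads with invertible generators\texorpdfstring{\\}{ }
    model weak higher categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
    We prove that the opetopic \(n\)-categories of Baez and Dolan have the same
    homotopy theory as the weak \(n\)-categories defined by iterated enrichment,
    for every \(n\). We also prove an infinite-dimensional version. Viewing an
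    opetopic set with marked cells as a many-to-one computad with invertible
    generators, we construct the \((\infty,\infty)\)-category that it generates,
    and characterise by filling conditions the computads whose generators
    already account for all cells, with the marked ones accounting for the
    invertible cells. We then show that inverting the weak equivalences in the
    ordinary category of these computads and generator-preserving morphisms
    gives the \(\infty\)-category of \((\infty,\infty)\)-categories. The results
    hold for coherent algebras over any coloured operad, and they include the
    homotopy hypothesis for opetopic groupoids.
\end{abstract}

\end{frontmatter}


\section{Introduction}
\label{sec:intro}

A computad describes a higher category by listing generating cells one dimension
at a time. Benjamin, Champin and Markakis~\cite{BCM} have shown that some
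generators of a computad for weak \(\omega\)-categories may be declared
invertible, and that such computads form a presheaf topos once morphisms are
required to be rigid, that is, to send generators to generators. One may ask how
much of higher category theory can take place in a combinatorial category of
this kind. The opetopic definition of Baez and Dolan~\cite{BD}, and the
multitopic one of Hermida, Makkai and Power~\cite{HMP,Makkai}, propose that all
of it can. There a weak \(n\)-category is itself a computad, in which the target
of each generator is a single generator. No composition operations are given: a
composite of a pasting diagram is the target of a \emph{universal} generator out
of it, and a weak functor is a rigid morphism preserving universality. Baez and
Dolan suggested that another definition should count as the same as theirs when
it gives an equivalent homotopy category. To our knowledge, no comparison with
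the standard models has been obtained for any \(n\ge 3\).

We carry out this comparison in all dimensions. Universality is defined by
downward recursion from dimension \(n+1\), so to include the case \(n=\omega\)
we make the universal cells part of the structure, as the invertible generators
are in~\cite{BCM}. A marked opetopic set \(X\) freely generates an
\((\infty,\infty)\)-category \(\abs X\) in which the marked cells are
invertible. We call \(X\) an \emph{opetopic \(\omega\)-category} when it
satisfies four conditions modelled on those of Baez and Dolan. We show that
these hold exactly when every cell of \(\abs X\) with opetopic boundary is
equivalent to a generator, and the marked generators are precisely the
invertible ones.

Our main result, Theorem~\ref{thm:main}, states that \(X\mapsto\abs X\) exhibits
the \(\infty\)-category of \((\infty,\infty)\)-categories as the localisation of
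the ordinary category of opetopic \(\omega\)-categories at an explicit class of
weak equivalences. Likewise, the category of opetopic \(n\)-categories localises
to the \(\infty\)-category of weak \(n\)-categories, and the category of
opetopic \(n\)-groupoids to that of homotopy \(n\)-types. Rigid morphisms thus
recover the full spaces of functors, and not only the homotopy category.

The proof works with the \(n\)-coherent algebras of Baez and Dolan over an
arbitrary operad \(O\), which we identify with \(O\)-monoidal \(n\)-categories.
This generality makes an induction possible. An \(O\)-monoidal \(n\)-category
with a chosen set of objects is determined by the \((n-1)\)-categories of arrows
\(f(x_1,\dots,x_r)\to y\), and these form an algebra over a slice of \(O\).
Repeating this step lowers the dimension until only sets remain. The infinite
case is reduced to the finite one by taking cores and truncations of \(\abs X\).

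\subsection*{Related Work}

Cheng related the opetopic and multitopic foundations~\cite{ChengFound} and
compared opetopic \(n\)-categories with the classical notions for
\(n\le 2\)~\cite{ChengBicat}. The latter is the closest earlier result. Opetopic
sets were identified with many-to-one computads by Harnik, Makkai and
Zawadowski~\cite{HMZ} and by Ho~Thanh~\cite{HoThanh}. The weak \(n\)-categories
we compare with are those of Gepner and Haugseng~\cite{GH}. For their agreement
with the other homotopical models, we refer to Haugseng~\cite{Haugseng} and to
Barwick and Schommer-Pries~\cite{BSP}.

The idea that slicing trades a categorical dimension for a more complicated
operad is the original motivation of Baez and Dolan. Its first instance is the
description of monoidal categories as representable multicategories by
Hermida~\cite{Hermida}. Our homotopical form of it relies on straightening and
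on the rectification of \(\infty\)-operads, and Lemma~\ref{lem:slice-spaces} is
a relative version of a result of Chu and Haugseng~\cite{CH}. Finster, Allioux
and Sozeau~\cite{FAS} use iterated slicing to define \(\infty\)-groupoids in
type theory. Their cells form types, whereas ours form sets.
Zawadowski~\cite{Zawadowski} has shown that a different category of shapes,
positive opetopes with contractions, is a test category. Our use of markings
follows Verity~\cite{Verity} and Henry and Loubaton~\cite{HL}.

\subsection{Overview of the paper}

Section~\ref{sec:opetopic-sets} recalls slice operads and opetopic sets, and
Section~\ref{sec:definition} defines opetopic categories of finite and infinite
dimension. In Section~\ref{sec:free}, we extend slicing to monoidal
\((\infty,\infty)\)-categories and construct \(\abs X\). In
Section~\ref{sec:comparison}, we show that opetopic categories are the same as
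resolutions of \((\infty,\infty)\)-categories. Section~\ref{sec:localisation}
proves that forgetting the resolution is a localisation.


\section{Opetopic sets}
\label{sec:opetopic-sets}

\noindent
We begin with the two constructions on operads from which opetopic sets are
built. Everything in this section is known. By an \emph{operad} we mean a
coloured symmetric operad in sets. We write \(f\colon(c_1,\dots,c_r)\to c\) for
an operation, \(1\) for the identity operations, and \(g\circ_i f\) for partial
composition.

\subsection{Slice operads}

\begin{definition}\label{def:pullback}
    Let \(S\) be a set over the colours of an operad \(O\), with fibres \(S_c\).
    The operad \(O_S\) has colours \(S\). Its operations are the triples
    \((f;x;y)\), where \(f\colon(c_1,\dots,c_r)\to c\) is an operation of \(O\),
    \(x\in\prod_i S_{c_i}\) and \(y\in S_c\). They compose as in \(O\).
\end{definition}

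\begin{definition}\label{def:slice}
    The \emph{slice} \(O^+\) has the operations of \(O\) as its colours. An
    operation \((f_1,\dots,f_k)\to g\) of \(O^+\) is a planar rooted tree with
    coloured edges, numbered leaves and \(k\) numbered vertices, whose \(i\)-th
    vertex is labelled by \(f_i\) and whose composite in \(O\) is \(g\).
    Composition substitutes trees into vertices.
\end{definition}

\noindent
The trees without vertices are the nullary operations, and their outputs are the
identities of \(O\). We abbreviate \((O_S)^+\) to \(O_S^+\). Slicing is
functorial, and it has the following properties~\cite{BD}.
\begin{enumerate}[label=(S\arabic*)]
    \item The symmetric groups act freely on the operations of \(O^+\).
        \label{S1}
    \item An \(O^+\)-algebra in sets is an operad \(M\) with a morphism
        \(M\to O\) that is the identity on colours. Its value at \(f\) is the
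        fibre over \(f\), and restriction of algebras corresponds to pullback of
        operads.\label{S2}
\end{enumerate}

Definition~\ref{def:slice} is the \emph{ordered} convention of Baez and Dolan.
When the symmetric groups act freely on \(O\), there is also an \emph{unordered}
convention, in which the colours of \(O^+\) are the orbits of operations and the
trees are not planar. This is the slice of polynomial
monads~\cite{ChengFound,KJBM}, and it satisfies \ref{S1} and \ref{S2} as well.
Our results hold in both conventions, with the same proofs. We fix one of them,
and write \(\Op\) for the category of all operads in the first case, and for the
category of operads with free actions in the second.

\subsection{Frames and niches}

\begin{definition}\label{def:opetopic-set}
    An \emph{\(O\)-opetopic set} \(X\) is a sequence of sets \(X_k\) for
    \(k\ge 0\), where \(X_k\) is a set over the colours of the operad \(O_k\)
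    defined recursively by
    \begin{align}
        O_0 &= O & O_{k+1} &= (O_k)_{X_k}^+
    \end{align}
    A \emph{morphism} \(X\to Y\) is a sequence of functions \(X_k\to Y_k\), each
    lying over the morphism of operads induced by the previous ones, starting
    from the identity of \(O\). We denote the resulting category by
    \(\oSet(O)\).
\end{definition}

\noindent
The elements of \(X_k\) are the \emph{\(k\)-cells}, and the colours of \(O_k\)
are the \emph{\(k\)-frames}. A \((k+1)\)-frame is thus a triple \((f;x;y)\)
consisting of an operation \(f\) of \(O_k\), a list \(x\) of \(k\)-cells called
the \emph{sources}, and a \(k\)-cell \(y\) called the \emph{target}. Omitting
the target gives a \emph{\((k+1)\)-niche}. Omitting one of the sources as well
gives a \emph{punctured \((k+1)\)-niche}. A cell \emph{occupies} its frame, and
the niche and the punctured niches obtained from it. The \emph{shift}
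\(X^\uparrow=(X_1,X_2,\dots)\) of \(X\) is an \(O_1\)-opetopic set.

\begin{example}\label{ex:computads}
    Let \(I\) be the operad with one colour and only the identity operation. In
    the unordered convention, a \(1\)-frame of an \(I\)-opetopic set is a pair
    of \(0\)-cells, and a \(2\)-frame is a path of \(1\)-cells with a parallel
    \(1\)-cell. The category \(\oSet(I)\) is equivalent to that of many-to-one
    computads and rigid morphisms~\cite{HMZ,HoThanh}, the cells of an opetopic
    set being the generators of the computad.
\end{example}


\section{Opetopic categories}
\label{sec:definition}

\noindent
A punctured niche should be read as the functor that composes a variable cell
with some fixed ones. The definitions of this section express that certain of
these functors are equivalences, without mentioning composition.

\subsection{Solutions of punctured niches}

\begin{definition}\label{def:solution}
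    A \emph{marking} on \(X\) is a set of cells of positive dimension. For cells
    \(a,a'\) in the same frame, we write \(a\sim a'\) when \((1;a;a')\) has a
    marked occupant. Let \(\pi\) be a punctured niche with operation \(f\), and
    \(b\) a cell over the output colour of \(f\). A \emph{solution} of \(\pi\)
    at \(b\) is a cell \(a\) such that the frame with \(a\) in the puncture and
    with target \(b\) has a marked occupant. We say that \(\pi\) is
    \begin{itemize}
        \item \emph{solvable} when it has a solution at every \(b\),
        \item \emph{uniquely solvable} when, in addition, \(a\sim a'\) for any
            two solutions at the same \(b\),
        \item \emph{conservative} when every solution at a marked cell is
            marked.
    \end{itemize}
\end{definition}

\begin{definition}\label{def:descendants}
    Let \(u\) be a \((k+1)\)-cell with frame \((f;a;b)\). Let \(b'\) be a cell
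    in the frame of \(b\), and \(a'\) a cell in the frame of \(a_i\). The
    equations
    \begin{align}
        (1;b;b')\circ_1(f;a;b) &= (f;a;b') \label{eq:kappa}\\
        (f;a;b)\circ_i(1;a';a_i) &= (f;a_1,\dots,a',\dots,a_r;b)
            \label{eq:derived}
    \end{align}
    determine two binary operations of \(O_{k+1}\). Placing \(u\) in the input
    \((f;a;b)\) and leaving the other input empty gives two punctured
    \((k+2)\)-niches. We denote the first by \(\kappa(u,b')\). We denote the
    second by \(\pi(u,a')\), where \(\pi\) is the niche of \(u\) punctured at
    \(i\).

    The \emph{descendants} of a punctured niche \(\pi\) in a marked opetopic set
    form the smallest set that contains \(\pi\), and that contains every
    \(\rho(u,a')\) whenever it contains \(\rho\) and \(u\) is a marked occupant
    of \(\rho\).
\end{definition}

\noindent
In the ordered convention each of these niches has two versions, according to
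the numbering of its inputs, and our conditions are imposed on both. The niche
\(\kappa(u,b')\) stands for precomposition with \(u\), while \(\pi(u,a')\)
stands for the action of \(\pi\) on a hom.

\subsection{Finite and infinite dimensions}

\begin{definition}[Baez--Dolan]\label{def:n-coherent}
    Fix \(n\in\mathbb N\). The \emph{universal} cells of an \(O\)-opetopic set
    are defined by downward recursion.
    \begin{itemize}
        \item A cell of dimension above \(n\) is universal when it is the only
            occupant of its niche.
        \item A cell \(u\) of dimension \(1\le j\le n\) is universal when all
            descendants of dimension at most \(n+2\) of all \(\kappa(u,b')\) are
            solvable, with the universal cells of dimension above \(j\) taken as
            the marking.
    \end{itemize}
    An \emph{\(n\)-coherent \(O\)-algebra} is an \(O\)-opetopic set whose
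    marking by universal cells satisfies the following:
    \begin{enumerate}[label=(C\arabic*)]
        \item Every niche has a marked occupant.\label{C1}
        \item A marked cell of dimension at least \(2\) whose sources are all
            marked has a marked target.\label{C2}
    \end{enumerate}
    We write \(\Coh_n(O)\) for the category of \(n\)-coherent \(O\)-algebras and
    morphisms preserving universal cells. The objects of \(\Coh_n(I)\) are the
    \emph{opetopic \(n\)-categories}.
\end{definition}

\noindent
Punctured niches with solvable descendants are called \emph{balanced}
in~\cite{BD}. We stop the recursion at dimension \(n+2\), so that factorisations
of \(n\)-cells through universal cells are unique, as in the formulation of
Cheng~\cite{ChengBicat}. When \(n=\omega\) the recursion has no starting point,
and we take the marking as given.

\begin{definition}\label{def:omega-coherent}
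    An \emph{\(\omega\)-coherent \(O\)-algebra} is a marked \(O\)-opetopic set
    that satisfies \ref{C1}, \ref{C2} and the following:
    \begin{enumerate}[label=(C\arabic*),start=3]
        \item If \(u\) is marked, then all descendants of all \(\kappa(u,b')\)
            are solvable and conservative.\label{C3}
        \item If \(u\) has positive dimension and every \(\kappa(u,b')\) is
            uniquely solvable, then \(u\) is marked.\label{C4}
    \end{enumerate}
    They form a category \(\Coh_\omega(O)\) with the morphisms preserving marked
    cells. The objects of \(\Coh_\omega(I)\) are the \emph{opetopic
    \(\omega\)-categories}.
\end{definition}

\begin{definition}\label{def:weak-equivalence}
    A morphism \(\varphi\colon X\to Y\) in \(\Coh_n(O)\), for \(n\le\omega\), is
    a \emph{weak equivalence} when it reflects marked cells and, for every frame
    \(c\) of \(X\) and every occupant \(y\) of \(\varphi(c)\), there is an
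    occupant \(x\) of \(c\) with \(\varphi(x)\sim y\).
\end{definition}

\begin{example}\label{ex:groupoids}
    An \emph{opetopic \(n\)-groupoid}, for \(n\le\omega\), is an opetopic
    \(n\)-category in which all cells of positive dimension are marked. An
    opetopic \(\omega\)-groupoid is therefore an opetopic set subject only to
    filling conditions: every niche is occupied, and all descendants of all
    \(\kappa(u,b')\) are solvable.
\end{example}


\section{Free \texorpdfstring{\((\infty,\infty)\)}{(∞,∞)}-categories}
\label{sec:free}

\noindent
In this section we recall what we need about \((\infty,\infty)\)-categories,
define the slice of an algebra valued in them, and construct the algebra
generated by a marked opetopic set. An \emph{\(\infty\)-category} is an
\((\infty,1)\)-category. We write \(\Spc\), \(\Cat\) and \(\Opi\) for the
\(\infty\)-categories of spaces, \(\infty\)-categories and \(\infty\)-operads.
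We pass to a larger universe when necessary.

\subsection{Enrichment}

Let \(\Catw\) be the limit of the \(\infty\)-categories of
\((\infty,n)\)-categories along the core functors; see~\cite{ORW} for its
relation to other variants. We use the following standard
facts~\cite{GH,Goldthorpe,Loubaton}.
\begin{enumerate}[label=(E\arabic*)]
    \item \(\Catw\) is presentable, and is equivalent to the \(\infty\)-category
        of complete \(\infty\)-categories enriched in \((\Catw,\times)\).
        Filtered colimits commute with finite products, with homs, and with the
        space of objects \(C\mapsto C^\simeq\). An arrow that becomes invertible
        in a filtered colimit does so at some stage.\label{E1}
    \item The inclusion of \((\infty,n)\)-categories has a right adjoint
        \(\iota_n\), which discards the non-invertible cells above dimension
        \(n\).\label{E2}
    \item A \emph{\(0\)-category} is a set, and an \emph{\(n\)-category} is an
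        object of \(\Catw\) whose homs are \((n-1)\)-categories. The inclusion
        of \(n\)-categories into \((\infty,n)\)-categories has a left adjoint
        \(\tau_n\) preserving finite products, which replaces the \(n\)-fold
        homs by their sets of components. For \(k\le n\), the unit is bijective
        on equivalence classes of objects of each \(k\)-fold hom.\label{E3}
\end{enumerate}
We call a functor \emph{\(k\)-surjective} when it is essentially surjective on
every \(k\)-fold hom of its source, the \(0\)-fold hom being the source itself.
We call it \emph{conservative} when it reflects invertibility of cells of all
dimensions.

\begin{lemma}\label{lem:whitehead}
    A functor in \(\Catw\) is an equivalence in each of the following cases:
    \begin{enumerate}
        \item it is a functor of \(n\)-categories, \(k\)-surjective for
            \(k\le n+1\),
        \item it is a functor of \((\infty,n)\)-categories, \(k\)-surjective for
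            all \(k\),
        \item it is conservative and \(k\)-surjective for all \(k\).
    \end{enumerate}
\end{lemma}
\begin{proof}
    For \(n=0\), the first case describes a bijection and the second a weak
    homotopy equivalence. Both follow for all \(n\) by induction, as a fully
    faithful and essentially surjective functor is an equivalence. In the third
    case the functor remains \(k\)-surjective for all \(k\) after applying
    \(\iota_n\), so it is an equivalence on every core.
\end{proof}

\noindent
For \(C,v\in\Catw\), let \(C_v\) be the \(\infty\)-category obtained by applying
\(\Map(v,-)\) to the homs of \(C\). For the terminal object \(v=1\), this is the
underlying \(\infty\)-category of \(C\). The next lemma lets us reduce enriched
statements to unenriched ones.

\begin{lemma}\label{lem:enriched}
    The assignment \(C\mapsto(v\mapsto C_v)\) is a fully faithful functor
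    \(\Catw\to\Fun(\Catw^\op,\Cat)\) preserving finite products. Its image
    consists of the functors \(D\) such that every \(D(1)\to D(v)\) is
    essentially surjective, and the presheaf \(v\mapsto\Map_{D(v)}(x,y)\) is
    representable for all \(x,y\in D(1)\).
\end{lemma}
\begin{proof}
    Enriched \(\infty\)-categories, not necessarily complete, form a cartesian
    fibration over \(\Spc\). The fibre over \(Z\) consists of the functors
    \(\Delta_Z^\op\to\Catw\) satisfying a Segal condition that involves only
    finite products~\cite{GH}. The Yoneda embedding therefore identifies them
    with the functors from \(\Catw^\op\) to \(\Spc\)-enriched
    \(\infty\)-categories that have a constant space of objects and
    representable homs. Constancy is a property, because \(1\) is initial in
    \(\Catw^\op\).

    Now \(\Spc\)-enriched \(\infty\)-categories are Segal spaces~\cite{GH}, and
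    these are the essentially surjective functors from a space to an
    \(\infty\)-category~\cite{AF}. So an enriched \(\infty\)-category amounts to
    a functor \(D\) with representable homs and a map \(Z\to D(1)\) such that
    every \(Z\to D(v)\) is essentially surjective. It is complete exactly when
    \(Z\to D(1)^\simeq\) is an equivalence, in which case \(Z\) is determined by
    \(D\). All these identifications preserve finite products.
\end{proof}

\subsection{Slicing of algebras}

For an \(\infty\)-category \(\cV\) with finite products, we write
\(\Alg_O(\cV)\) for the \(\infty\)-category of \(O\)-algebras in \(\cV\), that
is, of functors \(O^\otimes\to\cV\) satisfying the Segal
condition~\cite[Section~2.4.2]{HA}. We omit \(\cV\) when it is \(\Catw\). The
\(\infty\)-category \(\Alg_O\) is presentable, and its limits and filtered
colimits are computed at each colour. We rely on three known theorems.
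\begin{enumerate}[label=(R\arabic*)]
    \item Unstraightening \(A\mapsto\int\!A\) identifies \(\Alg_O(\Cat)\),
        naturally in \(O\), with the cocartesian fibrations of
        \(\infty\)-operads over \(O\) and the maps preserving cocartesian
        operations~\cite[Sections~2.1 and~2.4.2]{HA}.\label{R1}
    \item Simplicial operads carry a model structure whose weak equivalences are
        the fully faithful and essentially surjective maps, and the operadic
        nerve identifies its localisation with \(\Opi\)~\cite{CM,CHH,HM}.
        \label{R2}
    \item If the symmetric groups act freely on an operad \(P\), then
        \(\Alg_P(\Spc)\) is the localisation of the category of simplicial
        \(P\)-algebras at the colourwise weak
        equivalences~\cite[Section~7]{PS}.\label{R3}
\end{enumerate}
In \ref{R1}, an operation \(u\) over \(f\) is cocartesian when \(-\circ_i u\) is
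an equivalence from the space of operations over \(g\) to the space of
operations over \(g\circ_i f\), whenever this is defined. A cocartesian
fibration has such a lift of every \(f\) for every choice of inputs. The colours
of \(\int\!A\) over \(c\) are the objects of \(A(c)\). Its operations \(x\to y\)
over \(f\) are the arrows \(f(x)\to y\), and the cocartesian ones are the
invertible arrows. In \ref{R2}, the references identify both sides with complete
dendroidal Segal spaces by mapping out of trees. The nerve respects these
identifications, since it preserves spaces of colours and of operations.

Let \(\Opf\) be the \(\infty\)-category of essentially surjective maps
\(S\to M\) from a set to an \(\infty\)-operad. It is coreflective among all maps
from a set to an \(\infty\)-operad, by passing to the full suboperad on the
essential image. Hence it has pullbacks, which are computed on the sets \(S\)
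and on the spaces of operations between their elements. Every simplicial operad
determines an object of \(\Opf\). Let \(\cE\) be the \(\infty\)-category of
pairs of an operad \(O\in\Op\) and a morphism \((S\to M)\to O\) in \(\Opf\) that
maps \(S\) bijectively to the colours of \(O\). Pullback makes \(\cE\to\Op\) a
cartesian fibration.

\begin{lemma}\label{lem:slice-spaces}
    The fibration \(\cE\to\Op\) is classified by \(O\mapsto\Alg_{O^+}(\Spc)\).
    The algebra corresponding to \(M\to O\) sends \(f\) to the space of
    operations over \(f\), and trees act on it by composition in \(M\).
\end{lemma}
\begin{proof}
    Let \(S\) be the set of colours of \(O\), and let \(E(O)\) be the ordinary
    category of \(S\)-coloured simplicial operads over \(O\). By \ref{S2}, this
    is the category of simplicial \(O^+\)-algebras. We have functors
    \begin{equation}
        \Alg_{O^+}(\Spc)\longleftarrow E(O)\longrightarrow\cE_O
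    \end{equation}
    Both are natural in \(O\): the first by \ref{S2}, and the second because
    pullbacks over sets of operations are homotopy pullbacks. Localisation being
    functorial, it suffices to show that both are localisations at the maps that
    are weak equivalences on spaces of operations. For the first, this follows
    from \ref{S1} and \ref{R3}.

    For the second, recall that localising a model category commutes with
    slicing over a fibrant object or under a cofibrant
    one~\cite[Section~7.6]{Cisinski}. The set \(S\) is cofibrant as a simplicial
    operad, so simplicial operads under \(S\) localise to \(\infty\)-operads
    under \(S\) by \ref{R2}. The inclusion of \(S\)-coloured simplicial operads
    into simplicial operads under \(S\) has a right adjoint, restriction of
    colours. Both adjoints preserve weak equivalences, the unit is invertible,
    and the counit at \(S\to M\) is a weak equivalence exactly when \(S\to M\)
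    is essentially surjective. Hence \(S\)-coloured simplicial operads localise
    to the fibre of \(\Opf\) over \(S\). They form a model category in which the
    discrete operad \(O\) is fibrant~\cite{CM}, so slicing over \(O\) finishes
    the proof.
\end{proof}

Let \(\cA\to\Op\) be the cartesian fibration classified by \(O\mapsto\Alg_O\).
Its cartesian arrows are those that are equivalences at each colour. For
\((O,A)\in\cA\), put \(\Ob A=\coprod_c A(c)^\simeq\). Let \(\cA^\flat\) be the
comma \(\infty\)-category of tuples \((O,A,S,s)\), where \(S\) is a set and
\(s\colon S\to\Ob A\) is a map of spaces. We call \(s\) \emph{surjective} when
it is surjective on components, and we write \(x\) for \(s(x)\). By restricting
\(A\) and \(s\), we see that \(\cA^\flat\) is a cartesian fibration over the
category \(\Fam\) of pairs \((O,S)\) as in Definition~\ref{def:pullback}.

\begin{definition}\label{def:representable}
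    Let \(M\) be an \(O_S^+\)-algebra. An object \(u\) of \(M(f;x;y)\) is
    \emph{cocartesian} when
    \begin{equation}
        -\circ_i u\colon M(g;z;w)\to M\bigl((g;z;w)\circ_i(f;x;y)\bigr)
    \end{equation}
    is an equivalence whenever \(z_i=y\). It is \emph{locally cocartesian} when
    this holds for \(g=1\). We call \(M\) \emph{representable} when for all
    \(f\) and \(x\), some \(M(f;x;y)\) has a cocartesian object.
\end{definition}

\begin{theorem}\label{thm:slicing}
    There is a functor \(\cA^\flat\to\cA\), written
    \((O,A,S,s)\mapsto(O_S^+,A^+)\), which preserves cartesian arrows and has
    the following properties.
    \begin{enumerate}
        \item There are natural equivalences \(A^+(f;x;y)\simeq\Hom(f(x),y)\).
            The nullary operations pick out identities, and the binary operation
            \((g;z;w)\circ_i(f;x;y)\) acts by
            \begin{equation}\label{eq:slice-composition}
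                (u',u)\mapsto u'\circ g(z_1,\dots,u,\dots,z_r)
            \end{equation}
        \item Let \((A,s)\) and \((B,t)\) lie over \((O,S)\), with \(s\)
            surjective. Then
            \begin{equation}
                \Map((A,s),(B,t))\to\Map(A^+,B^+)
            \end{equation}
            is an inclusion of components. Its image contains every morphism
            that, for all \(f\) and \(x\), sends some invertible arrow
            \(f(x)\to y\) with \(y\in S\) to an invertible arrow.
        \item Every representable \(O_S^+\)-algebra is equivalent to \(A^+\) for
            some \((A,s)\) with \(s\) surjective.
    \end{enumerate}
\end{theorem}
\begin{proof}
    Suppose first that \(A\) is an algebra in \(\Cat\). By \ref{R1}, the tuple
    \((O,A,S,s)\) functorially determines maps \(S\to\int\!A\to O\). The
    coreflection into \(\Opf\) sends \(S\to O\) to \(O_S\), so it sends these
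    maps to an object of \(\cE\) over \(O_S\). By Lemma~\ref{lem:slice-spaces},
    this is an \(O_S^+\)-algebra in spaces. Its value at \((f;x;y)\) is the
    space of arrows \(f(x)\to y\), and its operations are composition in
    \(\int\!A\).

    For an algebra \(A\) in \(\Catw\), apply this construction to the algebras
    \(A_v\) given by Lemma~\ref{lem:enriched}, with the maps
    \(S\to\Ob A_1\to\Ob A_v\). This is jointly functorial in \(v\) and
    \((O,A,S,s)\), so it gives an \(O_S^+\)-algebra in presheaves on \(\Catw\).
    The value at \((f;x;y)\) is represented by \(\Hom(f(x),y)\), so it is an
    algebra \(A^+\) in \(\Catw\). This proves the first property, which in turn
    shows that cartesian arrows are preserved.

    For the second property, Lemma~\ref{lem:enriched} and \ref{R1} identify
    morphisms \((A,s)\to(B,t)\) with the maps \(\int\!A_v\to\int\!B_v\), natural
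    in \(v\), that lie under \(S\) and over \(O\) and preserve cocartesian
    operations. Each \(S\to\int\!A_v\) is essentially surjective. By the
    coreflection and Lemma~\ref{lem:slice-spaces}, dropping the condition on
    cocartesian operations therefore gives \(\Map(A^+,B^+)\). As \(s\) is
    surjective, that condition can be tested on one cocartesian lift for each
    \(f\) and each list \(x\) of elements of \(S\). An invertible arrow
    \(f(x)\to y\) of \(A\) provides such a lift for every \(v\) at once.

    For the third property, let \(M\) be representable. By
    Lemma~\ref{lem:slice-spaces}, the algebras \(\Map(v,M)\) give maps
    \(S\to M_v\to O_S\to O\) natural in \(v\), the first being essentially
    surjective. Restriction along \(v\to1\) turns a cocartesian object of \(M\)
    into a cocartesian operation of every \(M_v\) over \(O\). An object of the
    fibre of \(M_v\) over a colour \(c\) is represented by some \(x\in S_{c'}\)
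    and an invertible operation \(c'\to c\). That operation has a cocartesian,
    hence invertible, lift \(x\to y\) with \(y\in S_c\). Thus \(S_c\) is
    essentially surjective onto the fibre. It follows that every \(M_v\to O\) is
    a cocartesian fibration, and that the transition maps preserve cocartesian
    operations. Straightening gives an \(O\)-algebra in
    \(\Fun(\Catw^\op,\Cat)\). Its value at \(c\) satisfies the first condition
    of Lemma~\ref{lem:enriched} by what we have just shown, and the second
    because its homs are represented by the \(M(1;x;y)\). It is therefore an
    algebra \(A\) in \(\Catw\) with a surjective \(s\), and \(A^+\simeq M\) by
    construction.
\end{proof}

\subsection{Diagrams and free algebras}

\begin{definition}\label{def:diagram}
    Let \(X\) be an \(O\)-opetopic set and \(A\in\Alg_O\). A \emph{diagram}
    \(d\colon X\to A\) is a sequence of maps \(d_k\colon X_k\to\Ob A^{(k)}\)
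    over the colours of \(O_k\), where \(A^{(0)}=A\) and
    \(A^{(k+1)}=(A^{(k)})^+\) is formed using \(d_k\).
\end{definition}

\noindent
A \((k+1)\)-cell with frame \((f;x;y)\) is sent to an arrow \(f(x)\to y\) in a
value of \(A^{(k)}\). We call the cell \emph{invertible in \(A\)} when this
arrow is invertible. If \(X\) is marked, we call \(d\) \emph{marked} when all
marked cells are invertible in \(A\). By Theorem~\ref{thm:slicing}, each value
of \(A^{(k)}\) is a \(k\)-fold hom of a value of \(A\).

Diagrams form an \(\infty\)-category \(\cD=\lim_k\cD_k\), where
\begin{align}\label{eq:tower}
    \cD_0 &= \Alg_O & \cD_{k+1} &= \cD_k\times_{\cA}\cA^\flat
\end{align}
Here \(\cD_k\to\cA\) picks out \((O_k,A^{(k)})\) and \(\cA^\flat\to\cA\) forgets
\(S\). All functors involved preserve cartesian arrows. By induction and passage
to the limit, \(\cD\to\oSet(O)\) is therefore a cartesian fibration. It
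restricts a diagram \(e\colon Y\to B\) along \(\varphi\colon X\to Y\) to a
diagram \(\varphi^*e\colon X\to B\). For a marked \(X\), we write \(\cD_X^\mk\)
for the full subcategory of marked diagrams in the fibre over \(X\).

\begin{proposition}\label{prop:free}
    For every marked \(O\)-opetopic set \(X\), there is an algebra \(\abs X\)
    such that \(\cD_X^\mk\) is equivalent over \(\Alg_O\) to the
    \(\infty\)-category of algebras under \(\abs X\). It is built from the
    initial algebra by attaching a cell for each unmarked cell of \(X\), and an
    invertible cell for each marked one. If all cells of dimension above \(n\)
    are marked, then \(\abs X\) takes values in \((\infty,n)\)-categories.
\end{proposition}
\begin{proof}
    The \(\infty\)-category \(\cD_X^\mk\) is the limit of the tower
    \(\cD_{X,k}^\mk\) of marked diagrams defined in dimensions below \(k\).
    Suppose that \(\cD_{X,k}^\mk\) consists of the algebras under some \(R_k\),
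    as it does for \(k=0\) with \(R_0\) initial. The next stage is the left
    fibration over it whose fibre at \(B\) is
    \begin{equation}\label{eq:fibre}
        \prod_{x\in X_k}B^{(k)}(\text{frame of }x)^\simeq
    \end{equation}
    with the factors at marked cells restricted to the invertible arrows. By the
    naturality in Theorem~\ref{thm:slicing}, the factor at \(x\) is the space of
    \(k\)-cells of some \(B(c_x)\) bounded by the image of a fixed sphere
    \(\Sphere^{k-1}\to R_k(c_x)\). Let \(L_c\) be the left adjoint to evaluation
    at \(c\). Put \(E_x=\Disk^k\) for unmarked \(x\). For marked \(x\), put
    \(E_x=\Disk^{k-1}\), which is the walking invertible \(k\)-cell by
    completeness. Then \(\cD_{X,k+1}^\mk\) consists of the algebras under the
    pushout
    \begin{equation}
        \begin{tikzcd}
            \coprod_{x\in X_k}L_{c_x}\Sphere^{k-1} \arrow[r] \arrow[d]
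                & R_k \arrow[d] \\
            \coprod_{x\in X_k}L_{c_x}E_x \arrow[r] & R_{k+1}
        \end{tikzcd}
    \end{equation}
    and we take \(\abs X=\colim_k R_k\).

    Suppose that all cells above dimension \(n\) are marked. The core
    \(\iota_n\) preserves products, so it acts on algebras. The counit
    \(\iota_nB\to B\) is an equivalence on spaces of \(k\)-cells with given
    boundary for \(k\le n\), and on spaces of invertible \(k\)-cells for all
    \(k\). By induction using~\eqref{eq:fibre}, it is an equivalence on spaces
    of marked diagrams. Taking \(B=\abs X\), we find that \(\abs X\) is a
    retract of \(\iota_n\abs X\).
\end{proof}


\section{Comparison with \texorpdfstring{\((\infty,\infty)\)}{(∞,∞)}-categories}
\label{sec:comparison}

\noindent
In general, \(\abs X\) has many cells that are not equivalent to generators. In
this section we show that the axioms of Section~\ref{sec:definition} are exactly
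what prevents this. We first translate the axioms into statements about
functors, and then reconstruct an algebra from them, in finite dimension and in
the limit.

\subsection{Resolutions}

\begin{definition}\label{def:resolution}
    A diagram \(d\colon X\to A\) is a \emph{resolution} when every \(d_k\) is
    surjective. Its \emph{natural marking} consists of the cells that are
    invertible in \(A\). A resolution is \emph{\(n\)-reduced} when \(A\) takes
    values in \(n\)-categories and \(d_k\) is a bijection of sets for all
    \(k\ge n\).
\end{definition}

\noindent
Given any diagram, a punctured \((k+1)\)-niche \(\pi\) with operation
\(f\colon(c_1,\dots,c_r)\to c\) and puncture at \(i\) determines a functor
\begin{equation}
    F_\pi=f(a_1,\dots,-,\dots,a_r)\colon A^{(k)}(c_i)\to A^{(k)}(c)
\end{equation}
By~\eqref{eq:slice-composition}, the niches of Definition~\ref{def:descendants}
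give the functors
\begin{align}
    F_{\kappa(u,b')} &= -\circ u
        &&\colon\Hom(b,b')\to\Hom(f(a),b') \label{eq:F-kappa}\\
    F_{\pi(u,a')} &= u\circ F_\pi(-)
        &&\colon\Hom(a',a_i)\to\Hom(F_\pi(a'),b) \label{eq:F-derived}
\end{align}

\begin{lemma}\label{lem:dictionary}
    Let \(d\colon X\to A\) be a marked diagram and \(\pi\) a punctured
    \((k+1)\)-niche.
    \begin{enumerate}
        \item Suppose that \(X\) satisfies \ref{C1}, that \(d_j\) is surjective
            for \(j\le N\), and that the descendants of \(\pi\) of dimension at
            most \(N+1\) are solvable. Then \(F_\pi\) is \(r\)-surjective for
            \(r\le N-k\).
        \item Suppose that \(d_k\) and \(d_{k+1}\) are surjective, and that
            every \((k+1)\)-cell invertible in \(A\) is marked. Then \(k\)-cells
            in the same frame satisfy \(a\sim a'\) exactly when they are
            equivalent in \(A^{(k)}\), and \(a\) is a solution of \(\pi\) at
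            \(b\) exactly when \(F_\pi(a)\simeq b\). In particular, \(\pi\) is
            solvable, or uniquely solvable, exactly when \(F_\pi\) is
            surjective, or bijective, on equivalence classes of objects.
    \end{enumerate}
\end{lemma}
\begin{proof}
    We prove the first part by induction on \(r\), for all \(\pi\) at once.
    Every object in the target of \(F_\pi\) is equivalent to a cell \(b\), and a
    solution \(a\) at \(b\) gives an invertible arrow \(F_\pi(a)\to b\). This is
    the case \(r=0\). For the inductive step, any two objects of the source are
    equivalent to cells \(a'\) and \(a\). By \ref{C1}, \(\pi\) has a marked
    occupant \(u\) with \(a\) in the puncture. By~\eqref{eq:F-derived}, the
    action of \(F_\pi\) on \(\Hom(a',a)\) differs from \(F_{\pi(u,a')}\) by an
    equivalence, and the inductive hypothesis applies to \(\pi(u,a')\).

    Under the hypotheses of the second part, a \((k+1)\)-frame \((f;x;y)\) has a
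    marked occupant exactly when there is an invertible arrow \(f(x)\to y\). All
    the claims follow from this and the surjectivity of \(d_k\).
\end{proof}

\begin{proposition}\label{prop:resolution-coherent}
    If \(d\colon X\to A\) is a resolution, then \(X\) with its natural marking
    is an \(\omega\)-coherent \(O\)-algebra.
\end{proposition}
\begin{proof}
    For a niche \((f;x)\), the object \(f(x)\) is equivalent to a cell \(y\),
    and the invertible arrow \(f(x)\to y\) is in turn equivalent to a cell. This
    proves \ref{C1}. For \(k\ge1\), the operations of \(O_k\) act on \(A^{(k)}\)
    through identities, reorderings and the
    composites~\eqref{eq:slice-composition}, so they preserve invertible arrows.
    This proves \ref{C2}.

    Let \(u\) be marked. By \eqref{eq:F-kappa}, \eqref{eq:F-derived} and
    induction, \(F_\rho\) is an equivalence for every descendant \(\rho\) of
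    \(\kappa(u,b')\). The same formulas show that an arrow is invertible if its
    image under \(F_\rho\) is. So \ref{C3} follows from
    Lemma~\ref{lem:dictionary}. Finally, if every \(\kappa(u,b')\) is uniquely
    solvable, then precomposition with \(u\) is bijective on equivalence classes
    of arrows into any object. By the Yoneda lemma, \(u\) is invertible in the
    homotopy category, hence invertible. This proves \ref{C4}.
\end{proof}

\begin{lemma}\label{lem:weak-equivalence}
    Let \((\varphi,F)\colon(X\to A)\to(Y\to B)\) be a morphism of resolutions in
    \(\cD\). Then \(\varphi\) preserves the natural markings, and it is a weak
    equivalence if and only if \(F\) is an equivalence.
\end{lemma}
\begin{proof}
    For each \(k\)-frame \(c\) of \(X\), the functor
    \(A^{(k)}(c)\to B^{(k)}(\varphi c)\) is the action of \(F\) on a \(k\)-fold
    hom, and it sends a cell \(x\) to \(\varphi(x)\). So \(\varphi\) preserves
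    invertibility. By Lemma~\ref{lem:dictionary}, \(\varphi\) is a weak
    equivalence exactly when these functors are essentially surjective and, for
    \(k\ge1\), reflect invertibility of the \(k\)-cells that are their objects.
    This holds when \(F\) is an equivalence. Conversely, surjectivity of the
    \(d_k\) shows inductively that every iterated hom of \(A\) is equivalent to
    some \(A^{(k)}(c)\), with \(c\) of the form \((1;a;b)\) when \(k\ge1\). So
    if \(\varphi\) is a weak equivalence, Lemma~\ref{lem:whitehead} applies to
    \(F\) at each colour.
\end{proof}

\subsection{Finite case}

\begin{proposition}\label{prop:finite}
    Let \(m\in\mathbb N\), and let \(X\) be a marked \(O\)-opetopic set that
    satisfies \ref{C1}, \ref{C2} and the following:
    \begin{enumerate}[label=(T\arabic*)]
        \item For every marked \(u\) of dimension at most \(m\), the descendants
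            of dimension at most \(m+2\) of all \(\kappa(u,b')\) are solvable.
            \label{T1}
        \item If two \((m+1)\)-cells with targets \(y\) and \(y'\) occupy the
            same niche, then the frame \((1;y;y')\) is occupied.\label{T2}
    \end{enumerate}
    Then there is a marked diagram \(d\colon X\to A\) that is initial among
    marked diagrams into algebras valued in \(m\)-categories. Moreover, \(d_k\)
    is surjective for \(k\le m+1\).
\end{proposition}
\begin{proof}
    We argue by induction on \(m\), for all operads \(O\) at once.

    Let \(m=0\). By \ref{C1} for \(2\)-niches, the occupied \(1\)-frames form a
    suboperad \(R\) of \(O_{X_0}\) containing all identities. Write
    \(x\approx y\) when \((1;x;y)\in R\). This relation is reflexive and
    transitive, and it is symmetric by \ref{T2} applied to \((1;x;y)\) and
    \((1;x;x)\). For all \(f\) and \(x\), there is some \(y\) with
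    \((f;x;y)\in R\) by \ref{C1}, and it is unique up to \(\approx\) by
    \ref{T2}. Since \(R\) is closed under composition, membership in \(R\)
    depends only on the classes of \(x\) and \(y\). Hence \(A=X_0/{\approx}\) is
    an \(O\)-algebra in sets, with
    \begin{equation}
        f([x])=[y]\quad\iff\quad(f;x;y)\in R
    \end{equation}
    For any algebra \(B\) in sets, \(B^{(1)}(f;x;y)\) is terminal when
    \(f(x)=y\) and empty otherwise, and the values of \(B^{(k)}\) are terminal
    for \(k\ge2\). A diagram \(X\to B\) is therefore a function on \(X_0\) that
    turns every element of \(R\) into an equation, and it is always marked. The
    quotient map is the initial such function, and \(d_0\) and \(d_1\) are
    surjective for it.

    Let \(m\ge1\). The shift \(X^\uparrow\), with the marking on \(X_1\)
    forgotten, satisfies the hypotheses for \(m-1\). We obtain an
    \(O_1\)-algebra \(M\) in \((m-1)\)-categories and a marked diagram
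    \(X^\uparrow\to M\), surjective in dimensions at most \(m\). We claim that
    the marked \(1\)-cells of \(X\) are cocartesian objects of \(M\).

    Let \(u\) be such a cell, with frame \((f;x;y)\). Then \(\kappa(u,y')\) is a
    punctured \(1\)-niche of \(X^\uparrow\), with functor
    \begin{equation}
        -\circ_1u\colon M(1;y;y')\to M(f;x;y')
    \end{equation}
    By \ref{T1} and Lemma~\ref{lem:dictionary} with \(k=0\) and \(N=m\), this
    functor is \(r\)-surjective for \(r\le m\). It is an equivalence by
    Lemma~\ref{lem:whitehead}, so \(u\) is locally cocartesian. Now let
    \((g;z;w')\) be a \(1\)-frame with \(z_i=y\). By \ref{C1}, there is a marked
    \(u'\) in some frame \((g;z;w)\). The \(2\)-niche formed by \(u'\) and \(u\)
    has a marked occupant, whose target is marked by \ref{C2} and equivalent to
    \(u'\circ_iu\) in \(M\). Hence both \(u'\) and \(u'\circ_iu\) are locally
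    cocartesian. In
    \begin{equation}
        M(1;w;w')\xrightarrow{-\circ_1u'}M(g;z;w')\xrightarrow{-\circ_iu}
        M\bigl((g;z;w')\circ_i(f;x;y)\bigr)
    \end{equation}
    the first functor and the composite are thus equivalences. So is the second,
    which proves the claim.

    By \ref{C1}, \(M\) is representable. Theorem~\ref{thm:slicing} gives an
    algebra \(A\) and a surjective \(d_0\colon X_0\to\Ob A\) with
    \(A^+\simeq M\). Together with \(X^\uparrow\to M\), this is a diagram
    \(d\colon X\to A\), surjective in dimensions at most \(m+1\). The homs of
    \(A\) are values of \(M\), so \(A\) takes values in \(m\)-categories.
    Precomposition with a marked \(1\)-cell is an equivalence on all homs, so
    the cell is invertible in \(A\). Thus \(d\) is marked.

    Finally, let \(e\colon X\to B\) be a marked diagram with \(B\) valued in
    \(m\)-categories. By~\eqref{eq:tower}, the space of morphisms \(d\to e\)
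    over \(X\) is the pullback
    \begin{equation}
        \Map((A,d_0),(B,e_0))\times_{\Map(A^+,B^+)}\Map(d^\uparrow,e^\uparrow)
    \end{equation}
    where \(d^\uparrow\) and \(e^\uparrow\) are the induced diagrams on
    \(X^\uparrow\). The last space is contractible by induction. The resulting
    morphism \(A^+\to B^+\) sends each marked \(1\)-cell to an invertible arrow,
    because \(e\) is marked. By \ref{C1} and the second part of
    Theorem~\ref{thm:slicing}, the pullback is contractible.
\end{proof}

\begin{theorem}\label{thm:n-coherent}
    An \(O\)-opetopic set \(X\) is an \(n\)-coherent \(O\)-algebra if and only
    if there is an \(n\)-reduced resolution \(X\to A\). In that case, the
    universal cells are the cells invertible in \(A\).
\end{theorem}
\begin{proof}
    Let \(d\colon X\to A\) be an \(n\)-reduced resolution. For \(k\ge n\), the
    algebra \(A^{(k)}\) takes values in sets, so a \((k+1)\)-niche \((f;x)\) has
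    exactly one occupant, the identity of \(f(x)\). Cells of dimension above
    \(n\) are therefore both universal and invertible. Suppose that the two
    notions agree above dimension \(j\), where \(1\le j\le n\), and let \(u\) be
    a \(j\)-cell. If \(u\) is invertible, then it is universal by
    Proposition~\ref{prop:resolution-coherent}. If \(u\) is universal, then
    Lemma~\ref{lem:dictionary} with \(k=j\) and \(N=n+1\) shows that every
    \(F_{\kappa(u,b')}\) is \(r\)-surjective for \(r\le n-j+1\). These are
    functors of \((n-j)\)-categories, hence equivalences, and so \(u\) is
    invertible. The two markings thus agree, and \(X\) is \(n\)-coherent by
    Proposition~\ref{prop:resolution-coherent}.

    Conversely, let \(X\) be \(n\)-coherent, with its universal cells marked.
    Every niche of dimension above \(n\) has exactly one occupant. Every frame
    \((1;y;y)\) is occupied, by \ref{C1} for the nullary niche with that output.
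    So \ref{T2} holds for \(m=n\), and \ref{T1} holds by definition. Let
    \(d\colon X\to A\) be given by Proposition~\ref{prop:finite}. If
    \(d_n(y)=d_n(y')\), then \((1;y;y')\) is occupied because \(d_{n+1}\) is
    surjective. It has the same niche as \((1;y;y)\), so \(y=y'\). For \(k>n\),
    each \(k\)-frame has at most one occupant, so \(d_k\) is injective as well.

    It remains to prove that \(d_k\) is surjective for \(k\ge n+2\). The values
    of \(A^{(k)}\) are then terminal, so we must show that every \(k\)-frame
    \((f;x;y)\) is occupied. The niche \((f;x)\) has an occupant, whose target
    lies in the frame of \(y\). As \(k-1>n\), that target is \(y\).
\end{proof}

\noindent
In particular, \(\Coh_n(O)\) is a full subcategory of \(\Coh_\omega(O)\).

\subsection{Limit case}

The \emph{\(n\)-core} of a marked opetopic set \(X\) is the marked opetopic
subset \(\iota_nX\) that has the same cells as \(X\) in dimensions at most
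\(n\), and whose \(k\)-cells for \(k>n\) are the marked \(k\)-cells of \(X\)
occupying a frame of \(\iota_nX\). If \(P'\) is a suboperad of \(P\), then
\((P')^+\) is a full suboperad of \(P^+\), since a tree whose labels and
composite lie in \(P'\) is a tree of \(P'\). The operads of \(\iota_nX\) are
therefore full suboperads of those of \(X\). Consequently, a frame of \(X\)
belongs to \(\iota_nX\) exactly when its sources and its target do.

\begin{lemma}\label{lem:core}
    Let \(X\) be an \(\omega\)-coherent \(O\)-algebra and \(Y=\iota_nX\). Then
    the universal marked diagram \(Y\to\abs Y\) is a resolution, and the marking
    of \(Y\) is the natural one.
\end{lemma}
\begin{proof}
    We first check that \(Y\) satisfies the hypotheses of
    Proposition~\ref{prop:finite} for every \(m\ge n\). A \((k+1)\)-niche of
    \(Y\) has a marked occupant in \(X\), whose target occupies a frame of
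    \(Y\). If \(k>n\), the sources are marked, so the target is marked by
    \ref{C2}. In all cases the target and the occupant lie in \(Y\), which gives
    \ref{C1}. Condition \ref{C2} is inherited from \(X\).

    Let \(u\) be a marked cell of \(Y\), and \(\rho\) a descendant in \(Y\) of
    some \(\kappa(u,b')\), of dimension \(k+1\). By \ref{C3}, \(\rho\) has a
    solution \(a\) in \(X\) at any given cell \(b\) of \(Y\), and \(a\) occupies
    a frame of \(Y\). If \(k>n\), then \(b\) is marked, and so is \(a\) because
    \(\rho\) is conservative. Hence \(a\) and the marked occupant witnessing it
    lie in \(Y\), so \(\rho\) is solvable in \(Y\). This gives \ref{T1}. It also
    gives \ref{T2}: an \((m+1)\)-cell \(u\) of \(Y\) with target \(y\) is
    marked, and a solution of \(\kappa(u,y')\) at the other cell occupies
    \((1;y;y')\).

    By Proposition~\ref{prop:free}, \(\abs Y\) takes values in
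    \((\infty,n)\)-categories. For \(m\ge n\), \ref{E3} shows that
    \(\tau_m\abs Y\) is the reflection of \(\abs Y\) into algebras valued in
    \(m\)-categories. So \(Y\to\tau_m\abs Y\) is the initial diagram of
    Proposition~\ref{prop:finite}, and is surjective in dimensions at most
    \(m\). By \ref{E3} again, the same holds for \(Y\to\abs Y\). As \(m\) is
    arbitrary, this diagram is a resolution.

    It remains to show that cells invertible in \(\abs Y\) are marked. This is
    clear above dimension \(n\). Suppose that it holds in dimension \(j+1\),
    where \(1\le j\le n\), and let \(u\) be an invertible \(j\)-cell. Every
    \(F_{\kappa(u,b')}\) is an equivalence, so \(\kappa(u,b')\) is uniquely
    solvable in \(Y\) by Lemma~\ref{lem:dictionary}. This condition involves
    only cells of dimension at most \(j\) and marked cells of dimension \(j+1\),
    which are the same in \(X\) and \(Y\). So \(u\) is marked by \ref{C4}.
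\end{proof}

\begin{theorem}\label{thm:omega-coherent}
    For a marked \(O\)-opetopic set \(X\), the following are equivalent:
    \begin{enumerate}
        \item \(X\) is an \(\omega\)-coherent \(O\)-algebra,
        \item \(X\to\abs X\) is a resolution whose natural marking is the given
            one,
        \item there is a resolution \(X\to A\) whose natural marking is the
            given one.
    \end{enumerate}
    In the last case, the induced morphism \(\abs X\to A\) is an equivalence.
\end{theorem}
\begin{proof}
    The second condition implies the third, and the third implies the first by
    Proposition~\ref{prop:resolution-coherent}. Assume the first. The cores
    \(\iota_nX\) form an increasing sequence, and \(\iota_nX\) agrees with \(X\)
    in dimensions at most \(n\). Each stage of the tower~\eqref{eq:tower} thus
    stabilises in \(n\), so that
    \begin{align}
        \cD_X^\mk &\simeq \lim_n\cD_{\iota_nX}^\mk &
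        \abs X &\simeq \colim_n\abs{\iota_nX}
    \end{align}
    By \ref{E1}, for every \(k\)-frame \(c\) we obtain
    \begin{equation}
        \abs X^{(k)}(c)\simeq\colim_{n\ge k}\abs{\iota_nX}^{(k)}(c)
    \end{equation}
    Every object of this colimit comes from some stage, and so is equivalent to
    a cell by Lemma~\ref{lem:core}. A cell that is invertible in \(\abs X\) is
    invertible in some \(\abs{\iota_nX}\), and so is marked by the same lemma.
    This proves the second condition. The final claim is
    Lemma~\ref{lem:weak-equivalence} applied to the identity of \(X\).
\end{proof}


\section{The localisation of rigid morphisms}
\label{sec:localisation}

\noindent
We finish by passing from objects to homotopy theories. Let \(\Res(O)\) be the
full subcategory of \(\cD\) on the resolutions. We first show that this
\(\infty\)-category is an ordinary category, and then that the choice of a
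resolution is homotopically unique.

\begin{proposition}\label{prop:res-coh}
    The functor \(\Res(O)\to\Coh_\omega(O)\) that sends a resolution to its
    naturally marked opetopic set is an equivalence. It identifies the
    \(n\)-reduced resolutions with \(\Coh_n(O)\).
\end{proposition}
\begin{proof}
    The functor is well defined by Proposition~\ref{prop:resolution-coherent}
    and Lemma~\ref{lem:weak-equivalence}, and essentially surjective by
    Theorem~\ref{thm:omega-coherent}. Let \(d\colon X\to A\) and
    \(e\colon Y\to B\) be resolutions, and let \(\varphi\colon X\to Y\) preserve
    the natural markings. Since \(\cD\to\oSet(O)\) is a cartesian fibration, the
    space of morphisms \(d\to e\) over \(\varphi\) is the space of morphisms
    \(d\to\varphi^*e\) over \(X\). The diagram \(\varphi^*e\) is marked, and
    \(d\) is initial in \(\cD_X^\mk\) by Theorem~\ref{thm:omega-coherent}. So
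    this space is contractible, and the functor is fully faithful. The last
    claim follows from Theorem~\ref{thm:n-coherent}.
\end{proof}

\noindent
Composing the inverse equivalence with the projection \(\Res(O)\to\Alg_O\) makes
\(X\mapsto\abs X\) a functor on \(\Coh_\omega(O)\). By
Lemma~\ref{lem:weak-equivalence}, it inverts exactly the weak equivalences.

\begin{lemma}\label{lem:lifts}
    Let \(K\) be a small ordinary category and \(A\colon K\to\Alg_O\) a functor.
    The \(\infty\)-category \(\mathcal L(A)\) of lifts of \(A\) to \(\Res(O)\)
    is weakly contractible. If \(A\) takes values in algebras of
    \(n\)-categories, the same holds for the lifts to \(n\)-reduced resolutions.
\end{lemma}
\begin{proof}
    Every functor \(T\colon K\to\Spc\) receives an objectwise surjective map
    from a functor to sets. Indeed, choose sets \(G_j\) with surjective maps
    \(G_j\to T(j)\), and take the induced map from
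    \(\coprod_jK(j,-)\times G_j\).

    By~\eqref{eq:tower}, extending a lift of \(A\) from \(\cD_k\) to
    \(\cD_{k+1}\) amounts to choosing a functor \(X_k\colon K\to\Set\) with a
    natural map to \(\Ob A^{(k)}\). Choosing a surjective map for every \(k\)
    shows that \(\mathcal L(A)\) is not empty.

    Given two lifts \(X\) and \(Y\), we construct a span \(X\leftarrow Z\to Y\)
    in \(\mathcal L(A)\) by recursion. Suppose that it is defined in dimensions
    below \(k\). Write \(T_X\), \(T_Y\) and \(T_Z\) for the functors
    \(\Ob A^{(k)}\) formed using the three lifts, so that we have maps
    \(T_X\leftarrow T_Z\to T_Y\). The projection
    \begin{equation}
        T=X_k\times_{T_X}T_Z\times_{T_Y}Y_k\longrightarrow T_Z
    \end{equation}
    is surjective, because surjections are stable under pullback. Any surjective
    map to \(T\) from a functor \(Z_k\colon K\to\Set\) extends the span to
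    dimension \(k\). Hence \(\mathcal L(A)\) is connected.

    For a finite poset \(J\), the \(\infty\)-category \(\Fun(J,\mathcal L(A))\)
    consists of the lifts of \(J\times K\to K\to\Alg_O\), so it is connected as
    well. Every functor \(J\to\mathcal L(A)\) is therefore null-homotopic on
    classifying spaces. By simplicial approximation, every map from a sphere to
    the classifying space of \(\mathcal L(A)\) is represented by a simplicial
    map from an iterated barycentric subdivision of the boundary of a simplex,
    and such a subdivision is the nerve of a finite poset. So \(\mathcal L(A)\)
    is weakly contractible.

    In the \(n\)-reduced case, the spaces \(\Ob A^{(k)}\) are sets for
    \(k\ge n\), and \(T\to T_Z\) is a bijection. In these dimensions we take
    \(X_k=\Ob A^{(k)}\) and \(Z_k=T\), and the rest of the argument is the same.
\end{proof}

\begin{theorem}\label{thm:main}
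    Let \(O\) be an operad, and let \(W\) denote the weak equivalences. The
    functor \(X\mapsto\abs X\) induces equivalences of \(\infty\)-categories
    \begin{align}
        \Coh_\omega(O)[W^{-1}] &\simeq \Alg_O(\Catw) &
        \Coh_n(O)[W^{-1}] &\simeq \Alg_O(\Cat_n)
    \end{align}
    where \(n\in\mathbb N\) and \(\Cat_n\) is the \(\infty\)-category of
    \(n\)-categories. The same holds for any full subcategory of either
    right-hand side, closed under equivalences, and its preimage.
\end{theorem}
\begin{proof}
    Let \(\mathcal R\to\mathcal B\) be any of the functors in the statement. We
    use the following theorem of Mazel-Gee~\cite{MG}. Write
    \(\Fun([p],\mathcal R)^W\) for the subcategory of \(\Fun([p],\mathcal R)\)
    whose morphisms are the objectwise weak equivalences. Then
    \(\mathcal R[W^{-1}]\) is the complete Segal space generated by the
    simplicial space that sends \([p]\) to the classifying space of
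    \(\Fun([p],\mathcal R)^W\).

    By Lemma~\ref{lem:weak-equivalence} and Proposition~\ref{prop:res-coh}, the
    fibres of
    \begin{equation}
        \Fun([p],\mathcal R)^W\to\Fun([p],\mathcal B)^\simeq
    \end{equation}
    are the \(\infty\)-categories of lifts in Lemma~\ref{lem:lifts} for
    \(K=[p]\). A functor to an \(\infty\)-groupoid with weakly contractible
    fibres is an equivalence on classifying spaces. The simplicial space above
    is therefore the complete Segal space of \(\mathcal B\).
\end{proof}

\begin{corollary}\label{cor:categories}
    For every \(n\in\mathbb N\), inverting the weak equivalences turns
    \begin{enumerate}
        \item opetopic \(n\)-categories into weak \(n\)-categories,
        \item opetopic \(\omega\)-categories into
            \((\infty,\infty)\)-categories,
        \item opetopic \(\omega\)-categories whose cells above dimension \(n\)
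            are all marked into \((\infty,n)\)-categories,
        \item opetopic \(n\)-groupoids into homotopy \(n\)-types, and opetopic
            \(\omega\)-groupoids into spaces.
    \end{enumerate}
\end{corollary}
\begin{proof}
    Take \(O=I\). By Proposition~\ref{prop:free} and
    Theorem~\ref{thm:omega-coherent}, \(\abs X\) is an \((\infty,n)\)-category
    exactly when all cells of \(X\) above dimension \(n\) are marked. The
    \(n\)-categories that are \(\infty\)-groupoids are the \(n\)-types.
\end{proof}

\noindent
Baez and Dolan define \emph{monoidal} and \emph{stable} \(n\)-categories as the
\(n\)-coherent algebras over the associative and the commutative operad, in the
ordered convention. Specialising Theorem~\ref{thm:main} to these operads gives:

\begin{corollary}\label{cor:monoidal}
    The monoidal and the stable opetopic \(n\)-categories have the homotopy
    theories of monoidal and of symmetric monoidal weak \(n\)-categories
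    respectively.
\end{corollary}

\begin{corollary}\label{cor:rigid}
    Every \((\infty,\infty)\)-category is freely generated by a many-to-one
    computad with invertible generators. More generally, every homotopy coherent
    diagram of \((\infty,\infty)\)-categories indexed by a small category is
    generated by a strictly commuting diagram of such computads and rigid
    morphisms.
\end{corollary}
\begin{proof}
    Take \(O=I\) in the unordered convention. The diagram lifts to \(\Res(I)\)
    by Lemma~\ref{lem:lifts}, and we conclude by
    Theorem~\ref{thm:omega-coherent} and Example~\ref{ex:computads}.
\end{proof}

\begin{remark}\label{rmk:scope}
    For finite \(n\), Theorem~\ref{thm:main} concerns the existing definition,
    in which universality is a property. For \(n=\omega\), it concerns
    Definition~\ref{def:omega-coherent}, in which the marking is structure. It
    restricts to the \((\infty,\infty)\)-categories in which every coinductively
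    invertible cell is invertible~\cite{ORW}. We have not compared the resulting
    opetopic \(\omega\)-categories with the unmarked multitopic
    \(\omega\)-categories of Makkai~\cite{Makkai}.
\end{remark}


\end{document}
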